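\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{On collapsing K\"ahler metrics and holomorphic fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem*{rmk}{Remark}

\newcommand{\cf}{\emph{cf.} }
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\maketitle

\begin{abstract}
We show that on almost all of its volume, a compact K\"ahler manifold with a lower Ricci bound can collapse in only two ways: along flat manifolds, or along the fibres of an almost holomorphic fibration. No algebraic degeneration, polarisation or topological bound is assumed. In particular, a sufficiently collapsed Calabi-Yau 3-fold either has a holomorphic K3 fibration, or collapses with locally bounded curvature outside a set of small relative volume. The main step is a fibration theorem, which produces a proper holomorphic map from Gromov-Hausdorff closeness to a product and a spectral gap on 1-forms, with no lower bound on volume.
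\end{abstract}

\section{Introduction}

This paper is about the ways in which Calabi-Yau metrics of unit diameter can lose their volume. Two mechanisms are known. The first starts from a holomorphic fibration and shrinks the K\"ahler class of the fibres. It has been studied by Tosatti \cite{To}, Hein and Tosatti \cite{HT}, Sz\'ekelyhidi \cite{Sz} and many others. The basic example is the K3 fibred 3-fold of Y.~Li \cite{Li}, where the geometry at the scale of a fibre is $\C\times K3$. In the second mechanism the shortest directions form flat tori, as in the SYZ picture. It has been exhibited in various degenerations, for instance by Gross and Wilson \cite{GW}, Sun and Zhang \cite{SZ} and Y.~Li \cite{Li2}.

These works begin with a fibration or an algebraic degeneration, and deduce the behaviour of the metric. We go in the opposite direction. Assuming only that the volume is small, we show that there is no third mechanism, and that in the first case the metric forces the fibration to exist.

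Let $(X,g)$ be a compact connected K\"ahler manifold of complex dimension $n$. An \emph{almost holomorphic fibration} is a meromorphic map $X\dashrightarrow Y$ to a normal compact complex space with $0<\dim Y<n$, which restricts to a proper holomorphic surjection with connected fibres between dense Zariski open sets. A fibre is \emph{regular} if the map is a proper holomorphic submersion in a neighbourhood of it. We consider two open conditions on a point $x\in X$.

\begin{itemize}
\item The point $x$ is \emph{$\epsilon$-fibred} if it lies on a regular fibre $Z$ of an almost holomorphic fibration, such that $b_1(Z)=0$ and $Z$ has diameter less than $\epsilon$ in $X$.
\item The point $x$ is \emph{$\epsilon$-flat} if there are $r>0$ and a closed flat manifold $F$ of injectivity radius one and dimension $2n-k$, $0<k<2n$, with the following property. For $L=\epsilon^{-1}\diam F$, we have $rL<\epsilon$, and the ball of radius $L$ around $x$ in $r^{-2}g$ has pointed Gromov-Hausdorff distance less than $\epsilon$ from a ball of radius $L$ in $\R^k\times F$.
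\end{itemize}

The flat model has the full dimension $2n$. So if $g$ is Ricci flat and $\epsilon$ is small, Anderson's theorem \cite{An} shows that near an $\epsilon$-flat point the rescaled metric is smoothly close to the model. In other words the collapse there has locally bounded curvature.

\begin{thm}\label{structure}(\cf section \ref{structuresection})
For every $n$ and $\epsilon>0$ there is $v=v(n,\epsilon)>0$ with the following property. If $(X,g)$ is a compact K\"ahler manifold of dimension $n$ with
\[
\Ric\geq -g,\qquad \diam X=1,\qquad \Vol X<v,
\]
then outside a set of volume at most $\epsilon \Vol X$, every point of $X$ is $\epsilon$-flat or $\epsilon$-fibred.
\end{thm}

\begin{cor}\label{corollary}
In the situation of Theorem \ref{structure}, the $\epsilon$-flat points have volume at least $(1-\epsilon)\Vol X$ in each of the following cases:
\begin{itemize}
\item $h^{1,1}(X)=1$, in any dimension;
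\item $X$ is a 3-fold with trivial canonical bundle, which has no holomorphic map onto a curve with general fibre a K3 surface.
\end{itemize}
\end{cor}

\begin{rmk}
The constant is independent of the topology of $X$. Thus the corollary applies uniformly to all Calabi-Yau manifolds with $h^{1,1}=1$ of a given dimension, and to sequences which lie in no algebraic family. It supplies the region of bounded curvature asked for in \cite{Zh}. We do not claim that the flat fibres are Lagrangian.
\end{rmk}

The fibrations come from a local theorem. For a ball $B$, let $\lambda_j(B)$ be the $j$-th Neumann eigenvalue of the connection Laplacian on real 1-forms. This is the infimum, over $j$-dimensional spaces of 1-forms on $B$, of the maximum of $\int_B|\nabla\beta|^2/\int_B|\beta|^2$. If a large ball almost splits off $\R^k$, then $\lambda_1,\ldots,\lambda_k$ are small. Our hypothesis is that the next eigenvalue is not. We give $\C^m$ the K\"ahler form $\omega_0=\I\sum dw_j\wedge d\bar w_j$, and write $|w|^2=\sum|w_j|^2$.

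\begin{thm}\label{local}(\cf sections \ref{Koszulsection} and \ref{fibrationsection})
Given $n$ and $\kappa>0$ there is $\rho>0$, and given also $\epsilon>0$ there is $\delta>0$, such that the following holds. Let $B(p,\delta^{-1})$ be a relatively compact ball in a K\"ahler $n$-fold with $\Ric\geq-\delta g$. Suppose it has a pointed $\delta$-Gromov-Hausdorff approximation to the ball of the same radius in $\R^k\times F$, where $k\geq 1$ and $F$ is a compact length space of diameter at most one, possibly a point. Let $\Phi$ be the $\R^k$ component of the approximation, with $\Phi(p)=0$. Assume
\begin{equation}\label{gap}
\lambda_{k+1}(B(p,10))\geq \kappa.
\end{equation}
Then $k=2m$ is even. After a linear isometry $\R^k\simeq\C^m$, there are an open set $U\supset\{|\Phi|<\rho-\epsilon\}$ and a proper holomorphic surjection
\[
f:U\to\{w\in\C^m:|w|<\rho\},\qquad |f-\Phi|<\epsilon.
\]
All fibres of $f$ are connected, and the regular fibres have $b_1=0$.
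\end{thm}

There is no volume hypothesis, and $f$ may have singular fibres. One consequence is a holomorphic counterpart of Yamaguchi's fibration theorem \cite{Ya}, with Ricci curvature in place of sectional curvature. Equip a sequence of compact manifolds $X_i$ with their probability volume measures. A \emph{vertical field} is a sequence of 1-forms $\beta_i$ with $\norm{\beta_i}_{L^2}=1$ and $\norm{\nabla\beta_i}_{L^2}$ bounded, such that $\langle\beta_i,dh_i\rangle\to0$ in $L^1$ for all functions $h_i$ with $\norm{\Delta h_i}_{L^2}$ bounded. The model is the unit 1-form along a shrinking circle factor.

\begin{thm}\label{global}(\cf section \ref{gluingsection})
Let $X_i$ be compact K\"ahler $n$-folds with $\Ric\geq -g_i$, converging in the measured Gromov-Hausdorff sense to a compact space $X_\infty$ of essential dimension $k\geq1$. Suppose no subsequence carries a vertical field. Then $k=2m$, and for large $i$ there are open sets $U_i\subset X_i$ with $\Vol U_i/\Vol X_i\to1$, and proper holomorphic maps from $U_i$ onto complex manifolds of dimension $m$. Their fibres are connected, with diameters tending uniformly to zero, and the regular fibres have $b_1=0$. If $X_\infty$ is a closed Riemannian manifold, one can take $U_i=X_i$.
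\end{thm}

\begin{eg}
Some hypothesis is needed. A product of an elliptic curve with a very small elliptic curve has arbitrarily small flat K\"ahler deformations which contain no curves at all.
\end{eg}

Theorem \ref{local} may be viewed as a form of Kodaira's stability theorem \cite{Ko} in which smooth convergence is replaced by Gromov-Hausdorff convergence. The closest earlier results concern non-collapsed balls. Liu and Sz\'ekelyhidi \cite{LS} construct holomorphic charts on almost Euclidean balls, and Dai and Liu \cite{DL} construct holomorphic maps of generic rank $n$ on balls close to a metric cone. For collapsed Einstein metrics, curvature estimates were known in real dimension four under a bound on the Euler characteristic \cite{CT}, and in general when the local fundamental group has maximal rank \cite{NZ}.

The scheme for correcting an approximately holomorphic map is that of Dai and Liu \cite[section 2 and Appendix A]{DL}. This includes the Koszul complex, the algebraic cutoff in section \ref{exactsection} and the iteration in section \ref{iterationsection}; we give full proofs in the form we need. Their linear estimate relies on the cone geometry, and no such convexity is available along collapsing fibres. We replace it by a harmonic oscillator estimate, whose flat model is classical \cite{Bi}, and which isolates (\ref{gap}) as the only condition needed. The other new steps are the control of the cohomology of the fibres, the verification of (\ref{gap}) on singular limits in section \ref{gapsection}, and the passage from local to global fibrations in section \ref{structuresection}.

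\section{The Koszul-Dolbeault complex}\label{Koszulsection}

In this section and the next we work under the hypotheses of Theorem \ref{local}. Write $B_r=B(p,r)$, and normalise the measure so that $B_1$ has mass one. The doubling, Sobolev, Poincar\'e and mean value inequalities, and the Cheng-Yau gradient estimate, then hold with constants depending only on $n$ and the radius. Constants $C,c>0$ may depend on $n,\kappa$, and $o(1)$ denotes a quantity tending to zero with $\delta$. Unlabelled norms are $L^2$ norms.

\subsection{The meaning of the spectral condition (\ref{gap})}

On a K\"ahler manifold, the Weitzenb\"ock formula for $(0,q)$-forms involves only the Ricci curvature:
\begin{equation}\label{Weitzenbock}
2(\db+\db^*)^2=\nabla^*\nabla+\Ric,
\end{equation}
where $\Ric$ acts as a derivation, so is bounded below by $-n\delta$.

\begin{lem}\label{Moser}
Let $v$ be a smooth vector valued $(0,*)$-form on $B_{r+1}$, with $|(\db+\db^*)v|\leq K(|v|+h)$ for constants $K,h\geq 0$. Then
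\[
\sup_{B_r}|v|\leq C(n,r,K)\,(\norm{v}_{L^2(B_{r+1})}+h).
\]
\end{lem}

\begin{proof}
We may assume $h>0$. Put $G=(|v|^2+h^2)^{1/2}$ and $\psi=\chi^2G^{2q}v$, with $\chi$ a cutoff function and $q\geq0$. By (\ref{Weitzenbock}),
$\operatorname{Re}\int\langle\nabla v,\nabla\psi\rangle\leq C\int G(|\nabla\psi|+|\psi|)$.
The principal term on the left is $\int\chi^2G^{2q}(|\nabla v|^2+2q|\nabla G|^2)$. Since $|\nabla G|\leq|\nabla v|$, Cauchy-Schwarz gives
\[
\int\chi^2G^{2q}|\nabla G|^2\leq C\int(\chi^2+|\nabla\chi|^2)G^{2q+2}.
\]
Moser iteration finishes the proof.
\end{proof}

By Cheeger and Colding \cite{CC}, there are radii $R=R(\delta)\to\infty$ and harmonic maps $u:B_{2R}\to\R^k$ with $|\nabla u|\leq C(n)$ and
\begin{equation}\label{splitting}
\sup_{B_{2R}}|u-\Phi|+\int_{B_{2R}}\Big(\sum_{a,b}|\langle du^a,du^b\rangle-\delta^{ab}|+|\nabla^2u|^2\Big)=o(1).
\end{equation}
We let $R$ grow so slowly that the errors derived from (\ref{splitting}) remain $o(1)$ after multiplication by the constants depending on $R$ which occur below.

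Condition (\ref{gap}) says that the $du^a$ account for all almost parallel 1-forms. Precisely, in $L^2(B_{10})$,
\begin{equation}\label{span}
\operatorname{dist}(\beta,\operatorname{span}\{du^a\})\leq C\norm{\nabla\beta}+o(1)\norm{\beta}.
\end{equation}
Indeed, let $\beta'$ be the component of $\beta$ orthogonal to the $du^a$. Testing (\ref{gap}) on the span of $\beta'$ and the $du^a$ gives $(\sqrt\kappa-o(1))\norm{\beta'}\leq\norm{\nabla\beta'}$, while $\norm{\nabla\beta'}\leq\norm{\nabla\beta}+o(1)\norm\beta$.

Apply (\ref{span}) to $Jdu^a$. Up to $o(1)$, the complex structure preserves the span of the $du^a$, and acts on it as an orthogonal complex structure. So $k=2m$. After a rotation, the harmonic functions $b_j=(u^{2j-1}+\I u^{2j})/\sqrt2$ satisfy $\db b_j=o(1)$ in $L^2(B_{10})$. The same holds in $L^2(B_{2R})$ by the Poincar\'e inequality for $|\db b_j|$. Since $(\db+\db^*)\db b_j=0$, Lemma \ref{Moser} gives
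\begin{equation}\label{eta}
\eta:=\sup_{B_R}|\db b|=o(1).
\end{equation}

\subsection{The harmonic oscillator estimate}

Adjoin to the $(0,*)$-forms orthonormal odd generators $e_1,\ldots,e_m$ of degree $-1$. This gives a graded commutative algebra, with
\[
A^q=\bigoplus_l \Omega^{0,q+l}\otimes\Lambda^l\langle e_1,\ldots,e_m\rangle.
\]
The part of an element containing no $e_j$ is its \emph{leading part}. Let $\iota_j$ be the odd derivation $\partial/\partial e_j$, and define
\[
D=\db+\sum b_j\iota_j,\qquad Q(\gamma)=\norm{D\gamma}^2+\norm{D^*\gamma}^2.
\]
The operator $D^2=\sum(\db b_j)\iota_j$ has order zero and size $O(\eta)$.

\begin{prop}\label{oscillator}
Consider $Q$ on $B_R$ with the Dirichlet condition. On $A^1$ its first eigenvalue is at least $c$. On $A^0$ its first eigenvalue is $o(1)$, and its second is at least $c$.
\end{prop}

\begin{proof}
Put $\xi_j=\db\bar b_j$, and let $M$ be multiplication by $\sum\xi_je_j$. Expanding,
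\[
Q(\gamma)=\norm{\db\gamma}^2+\norm{\db^*\gamma}^2+\int|b|^2|\gamma|^2+\int\langle(M+M^*)\gamma,\gamma\rangle.
\]
By (\ref{Weitzenbock}),
\begin{equation}\label{crude}
\tfrac12\norm{\nabla\gamma}^2+\norm{\,|b|\gamma}^2\leq Q(\gamma)+C\norm\gamma^2.
\end{equation}
Let $\phi=e^{-|b|^2}=e^{-|u|^2/2}$ and write $\gamma=\phi\tilde\gamma$. Integration by parts and the harmonicity of $u$ give
\[
\norm{\nabla\gamma}^2=\norm{\phi\nabla\tilde\gamma}^2-\int\frac{\Delta\phi}{\phi}|\gamma|^2,\qquad
\frac{\Delta\phi}{\phi}=\Big|\sum u^a\nabla u^a\Big|^2-\sum|\nabla u^a|^2.
\]
Where the $du^a$ are orthonormal, $|b|^2-\Delta\phi/(2\phi)=m$.

Suppose for a moment that the $\xi_j$ are orthonormal. The $m$ summands of $M+M^*$ commute. On the algebra generated by $\xi_j,e_j$, the $j$-th summand has eigenvalues $-1,0,0,1$, the first with eigenvector $1-\xi_je_j$. Hence $m+M+M^*$ is nonnegative, its nonzero eigenvalues are at least one, and its kernel is
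\begin{equation}\label{kernel}
\{\Theta\beta:\ \beta\in\Lambda^*(\operatorname{span}\{\xi_j\}^\perp)\},\qquad\Theta=\prod(1-\xi_je_j).
\end{equation}
The leading part of $\Theta\beta$ is $\beta$, and $|\Theta\beta|^2=2^m|\beta|^2$.

In general, replace the $\xi_j$ at each point by a nearest orthonormal family, and let $\gamma^\perp$ be the component of $\gamma$ orthogonal to (\ref{kernel}). The errors in the potential are bounded by $C(R)$ and small in $L^1$, so they are $o(1)$ in each $L^p$, $p<\infty$. By the H\"older and Sobolev inequalities,
\begin{equation}\label{refined}
Q(\gamma)\geq\tfrac12\norm{\phi\nabla\tilde\gamma}^2+\norm{\gamma^\perp}^2-o(1)(\norm{\nabla\gamma}^2+\norm\gamma^2).
\end{equation}

Now suppose that along a sequence with $\delta\to0$ we have $\gamma\in A^q$ with $\norm\gamma=1$ and $Q(\gamma)\to0$. By (\ref{crude}), half of the mass of $\gamma$ lies in a ball of fixed radius, which we take to be at least $10$. On this ball $\nabla\tilde\gamma$ and $\gamma^\perp$ tend to zero by (\ref{refined}). So $|\tilde\gamma|$ is close in $L^2$ to a constant which is bounded below. The leading part $\beta$ of $\tilde\gamma$ is therefore a $(0,q)$-form which on $B_{10}$ satisfies
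\[
c\leq\norm\beta\leq C,\qquad\norm{\nabla\beta}\to0.
\]
If $q=1$, then also $\langle\beta,\xi_j\rangle\to0$ in $L^1$ by (\ref{kernel}). But by (\ref{span}), $\beta$ is asymptotic to a constant linear combination of the $\xi_j$, a contradiction. If $q=0$, the Poincar\'e inequality gives a contradiction provided $\int_{B_{10}}\beta=0$, which is a single linear condition on $\gamma$. This proves both lower bounds.

Finally, in the flat model $\phi\Theta$ is annihilated by $D$ and $D^*$. In our situation $D(\phi\Theta)$ and $D^*(\phi\Theta)$ are expressed through the errors in (\ref{splitting}) and (\ref{eta}), so are $o(1)$ in $L^2$. As $c\leq\norm{\phi\Theta}\leq C$, cutting off $\phi\Theta$ between $B_{R/2}$ and $B_R$ shows that the first eigenvalue on $A^0$ is $o(1)$.
\end{proof}

\subsection{Approximate exactness}\label{exactsection}

For $0<r\leq1$ put $\Omega_r=\{|b|<r\}\subset B_3$. This domain need not be pseudoconvex. Nevertheless we can solve approximately on all of it.

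\begin{prop}\label{exact}
Fix $r\in(0,1]$ and $q\in\{0,1\}$. On a subspace of codimension at most $1-q$ in the smooth bounded elements of $A^q(\Omega_r)$, there is a linear map $H$ to the smooth elements of $A^{q-1}(\Omega_r)$, such that
\[
\norm{H\beta}_\infty\leq C\norm\beta_\infty,\qquad
\norm{\beta-DH\beta}_\infty\leq C\norm{D\beta}_\infty+o(1)\norm\beta_\infty.
\]
The norms are taken on $\Omega_r$, and the constants may depend on $r$.
\end{prop}

\begin{proof}
Normalise $\norm\beta_\infty=1$. We first make $\beta$ compactly supported. On $\{|b|\geq r/4\}$ put $\theta_0=|b|^{-2}\sum\bar b_je_j$. Then $D\theta_0=1+\db\theta_0$ is invertible, as $\db\theta_0$ is nilpotent. The bounded element $\theta=\theta_0(D\theta_0)^{-1}$ satisfies $D\theta=1+O(\eta)$. Let $\chi$ be a smooth function of $|b|$, equal to one on $\Omega_{r/3}$ and supported in $\Omega_{r/2}$. Put
\[
\tau=(1-\chi)\theta,\qquad\sigma=\chi+(\db\chi)\theta.
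\]
Then $D\tau+\sigma=1+O(\eta)$ and $D\sigma=O(\eta)$. So $\beta'=\sigma\beta$ has compact support, and
\begin{equation}\label{cutoff}
\beta=D(\tau\beta)+\tau D\beta+\beta'+O(\eta),\qquad D\beta'=\sigma D\beta+O(\eta).
\end{equation}

If $q=0$, we impose that $\beta'$ is orthogonal to the unit first eigenform $\gamma_0$. By Proposition \ref{oscillator} we can solve the Dirichlet problem $(DD^*+D^*D)\gamma=\beta'$ on $B_R$, with $\gamma\perp\gamma_0$ if $q=0$. Put $a=D^*\gamma$ and $a'=D\gamma$. Then $\gamma,a,a'$ are bounded in $L^2(B_R)$, and
\begin{equation}\label{system}
(D+D^*)\gamma=a+a',\qquad(D+D^*)(a+a')=\beta'+O(\eta|\gamma|).
\end{equation}
Lemma \ref{Moser} bounds $\gamma,a,a'$ pointwise on $B_4$. Define $H\beta=\tau\beta+a$. By (\ref{cutoff}), it remains to estimate $\nu=\beta'-Da=D^*a'$.

Take a cutoff function $\zeta_0$ on $B_R$ with bounded gradient, equal to one on $B_{R-1}$. By (\ref{system}) and $D^2=O(\eta)$, we have $Q(\zeta_0(a+a'))\leq C$. Since $Q$ splits by degree, $\norm\nu_{L^2(B_{R-1})}\leq C$, independently of $R$. Also
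\begin{equation}\label{nu}
D\nu=D\beta'+O(\eta|a|),\qquad D^*\nu=O(\eta|a'|).
\end{equation}
Let $\zeta$ be supported in $B_{R-1}$, equal to one on $B_{R/2}$, with $|\nabla\zeta|\leq C/R$. Then
\[
Q(\zeta\nu)^{1/2}\leq C(\norm{D\beta}_\infty+\eta+R^{-1}).
\]
If $q=0$, we have in addition $\int\langle\zeta\nu,\gamma_0\rangle=\int\langle a',D(\zeta\gamma_0)\rangle=o(1)$. In both cases Proposition \ref{oscillator} gives $\norm{\zeta\nu}\leq C\norm{D\beta}_\infty+o(1)$. By (\ref{nu}) and Lemma \ref{Moser}, the same bound holds for $\sup_{B_3}|\nu|$.
\end{proof}

\section{The construction of the fibration}\label{fibrationsection}

\subsection{Correcting the splitting map}\label{iterationsection}

Let $H$ be given by Proposition \ref{exact} with $q=1$, $r=1$. Consider tuples $a=(a_1,\ldots,a_m)$ of smooth bounded elements of $A^0(\Omega_1)$, depending polynomially on a parameter $w\in\C^m$. Write $\norm{\cdot}_*$ for the supremum over $\Omega_1\times\{|w|\leq\rho_1\}$, with $\rho_1<1$ to be chosen. Define
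\[
D_a=D+\sum_l(a_l-w_l)\iota_l,\qquad s_j=D_ae_j=b_j-w_j+a_j,\qquad P_j(a)=D_as_j.
\]
The square of the odd derivation $D_a$ is a derivation which annihilates forms and sends $e_j$ to $P_j$. So $D_a^2=\sum P_l\iota_l$, and $D_aP_j=\sum P_l\,\iota_la_j$. It follows that
\[
\norm{DP}_*\leq C(\norm a_*+\rho_1)\norm P_*.
\]
For $h=HP(a)$, direct expansion gives $P(a-h)=P(a)-Dh+O((|a|+|w|+|h|)|h|)$. By Proposition \ref{exact},
\[
\norm{P(a-h)}_*\leq\big(o(1)+C(\rho_1+\norm a_*+\norm{P(a)}_*)\big)\norm{P(a)}_*.
\]
Fix $\rho_1$ with $C\rho_1\leq1/4$. Start from $a^{(0)}=0$, for which $P=\db b$, and set $a^{(l+1)}=a^{(l)}-HP(a^{(l)})$. For small $\delta$, induction gives
\[
\norm{P(a^{(l)})}_*\leq2^{-l}\eta,\qquad\norm{a^{(l+1)}-a^{(l)}}_*\leq C2^{-l}\eta.
\]

Let $S^{(l)}(x,w)\in\C^m$ be the leading part of $b-w+a^{(l)}$. It is holomorphic in $w$ and equals $b(x)-w+O(\eta)$, so $\partial_wS^{(l)}=-\mathrm{Id}+O(\eta)$ for $|w|\leq\rho_1/2$. Put $r=\rho_1/8$. For $x\in\Omega_{2r}$, the contraction principle gives a unique solution $w=f^{(l)}(x)$ of $S^{(l)}(x,w)=0$ in this ball. The maps $f^{(l)}$ are smooth, and converge uniformly to a map $f$ with $|f-b|\leq C\eta$.

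The leading part of $P_j$ is $\db_xS_j$ plus a combination of $S_1,\ldots,S_m$. So $|\db_xS^{(l)}|\leq2^{-l}\eta$ on the graph of $f^{(l)}$. Differentiating $S^{(l)}(x,f^{(l)}(x))=0$ gives $|\db f^{(l)}|\leq C2^{-l}\eta$. Hence $f:\Omega_{2r}\to\C^m$ is holomorphic. By the gradient estimate for harmonic functions,
\begin{equation}\label{closeness}
\sup_{\Omega_r}\big(|f-b|+|d(f-b)|\big)=o(1).
\end{equation}

\subsection{The proof of Theorem \ref{local}}

Take $\rho\leq r/4$ and $U=\{|f|<\rho\}\subset\Omega_{r/2}$. Then $f:U\to\{|w|<\rho\}$ is proper. By (\ref{closeness}) and (\ref{splitting}), $df$ has rank $m$ at some point of $\Omega_{r/2}$. All of $\Omega_{r/2}$ lies in one component of $\Omega_{2r}$, since paths in a ball times $F$ can be followed by chains of nearby points. So $f$ has generic rank $m$ on each component of $U$, and maps it onto the ball by Remmert's theorem.

Let $Z=f^{-1}(w)$ for a regular value $w$ with $|w|<\rho$, and put $D_f=\db+\sum(f_j-w_j)\iota_j$. Now $D_f^2=0$ exactly. The Koszul complex of $f-w$ resolves $\mathcal O_Z$, so $(A^*(\Omega_{2r}),D_f)$ computes $H^*(Z,\mathcal O_Z)$, by restriction of the leading part to $Z$. In particular each class is represented by a smooth bounded $D_f$-closed element on $\Omega_r$. The infimum of the sup norms of such representatives is a norm on $H^q(Z,\mathcal O_Z)$, as one sees by pairing with harmonic forms on $Z$.

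Apply Proposition \ref{exact} on $\Omega_r$. Since $D_f-D=O(\eta+\rho)$, we can fix $\rho=\rho(n,\kappa)$ so that for small $\delta$, every $D_f$-closed $\beta$ in the domain of $H$ satisfies
\begin{equation}\label{contraction}
\norm{\beta-D_fH\beta}_\infty\leq\tfrac14\norm\beta_\infty.
\end{equation}
For $q=1$ this gives $H^1(Z,\mathcal O_Z)=0$. So $b_1(Z)=0$, as $Z$ is K\"ahler.

For $q=0$, suppose $H^0(Z,\mathcal O_Z)$ contains a two dimensional subspace. By Auerbach's lemma this has a basis of unit vectors $h_1,h_2$ with $\norm{c_1h_1+c_2h_2}\geq\max|c_j|$. Choose representatives of norm less than $3/2$. Some combination of them with $\max|c_j|=1$ lies in the domain of $H$. By (\ref{contraction}) its class has norm less than $3/4$, a contradiction. So $Z$ is connected. The finite part of the Stein factorisation of $f$ thus has degree one over a normal base, and all fibres are connected. \qed

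\subsection{The proof of Theorem \ref{global}}\label{gluingsection}

We call a map $f:U\to\{|w|<\rho\}$ as in Theorem \ref{local} a \emph{tube}, and write $U'=\{|f|<\rho/2\}$, $U''=\{|f|<\rho/4\}$. By (\ref{closeness}), $|df|\leq C$.

\begin{lem}\label{gluing}
Given finitely many tubes $(U_\alpha,f_\alpha)$ in a manifold, suppose every fibre of any of them which meets $U'_\alpha$ lies in $U_\alpha$. Then they glue to a proper holomorphic map from $\bigcup U'_\alpha$ onto a complex manifold, with the same fibres.
\end{lem}

\begin{proof}
A compact connected analytic subset of $U_\alpha$ lies in a fibre of $f_\alpha$. So the fibres of $f_\alpha$ and $f_\beta$ through a point of $U'_\alpha\cap U'_\beta$ coincide. The resulting transition maps are holomorphic because $(f_\alpha)_*\mathcal O=\mathcal O$. The quotient is Hausdorff, since by properness every neighbourhood of a fibre contains a saturated one.
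\end{proof}

We use the following facts. Almost every point of $X_\infty$ has unique tangent cone $\R^k$, and any $k+1$ gradients are linearly dependent almost everywhere \cite{CC,CN}. Functions with locally bounded $W^{1,2}$ norms and locally $L^2$ bounded Laplacians subconverge locally in $W^{1,2}$, in the sense that the inner products of their gradients converge strongly in $L^1$ \cite{Ho,AH}.

We claim there is $\kappa=\kappa(n)>0$ with the following property. Suppose that after a fixed rescaling, $\Ric\geq-\delta g_i$ and the ball of radius $\delta^{-1}$ about $z\in X_\infty$ is $\delta$-close to a ball in $\R^k$, with $\delta$ small. Then $\lambda_{k+1}(B(z_i,10))\geq\kappa$ for large $i$, where $z_i\to z$.

Otherwise, along a subsequence there is a 1-form $\beta_i$ on $B(z_i,10)$ with mean square one and mean energy less than $\kappa$, which is $L^2$ orthogonal to the differentials of the splitting map $u_i$. Take $\kappa,\delta$ small. By the Poincar\'e inequality, the Gram matrix $G_i$ of $(du_i,\beta_i)$ is close to the identity on half of $B(z_i,1)$. Let $\varphi$ be a bump function on matrices supported near the identity, $\chi_i$ a cutoff function on the ball, and $\beta_i^\perp$ the component of $\beta_i$ pointwise orthogonal to the $du_i^a$. Then $\beta_i'=\chi_i\varphi(G_i)\beta_i^\perp$ is bounded, has $L^2$ norm bounded below, and satisfies
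\[
|\nabla\beta_i'|\leq C(1+|\nabla\beta_i|+|\nabla^2u_i|).
\]
If $\norm{\Delta h_i}$ is bounded, the facts above show that the Gram determinant of $(du_i,dh_i)$ tends to zero in measure. The $du_i^a$ are uniformly independent on the support of $\beta_i'$, so $\langle\beta_i',dh_i\rangle\to0$ in measure. It is bounded in $L^2$, hence tends to zero in $L^1$. After normalisation $\beta'_i$ is a vertical field, which proves the claim.

Let $\rho=\rho(n,\kappa)$ and fix $\epsilon\ll\rho$. By Egorov's theorem there are a compact set $K\subset X_\infty$ of measure at least $1-\epsilon$, and a single scale, at which all points of $K$ are as close to $\R^k$ as the claim and Theorem \ref{local} require. If $X_\infty$ is a closed Riemannian manifold we take $K=X_\infty$. At this scale, place tubes at the points of a finite $\rho/10$-net of $K$. Their fibres have diameter $O(\epsilon)$, so Lemma \ref{gluing} applies for large $i$. A diagonal argument as $\epsilon\to0$ finishes the proof. \qed

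\section{The spectral gap for non-collapsed fibres}\label{gapsection}

We now deduce (\ref{gap}) from the topology of the limit. For a smooth limit this is Bochner's argument. The difficulty is that a parallel form on the regular set might have periods on arbitrarily small loops near the singular set. We remove the periods approximately by passing to a large multiple, as Donaldson and Sun \cite{DS} do for the holonomy of a flat line bundle.

\begin{prop}\label{topologicalgap}
Let $B(p_i,R_i)$ be relatively compact balls in K\"ahler $n$-folds, with $R_i\to\infty$, $\Ric\geq-\delta_ig_i$, $\delta_i\to0$ and $\Vol B(p_i,1)\geq v>0$. Suppose they converge to $\R^k\times F$, where $k\geq 1$, $F$ is compact of diameter at most one, and every continuous map $F\to S^1$ lifts to $\R$. Then
$\liminf\lambda_{k+1}(B(p_i,10))>0$.
\end{prop}

We need two results on non-collapsed limits. Let $\mathcal R$ be the open set where the volume density exceeds $1-\epsilon_0(n)$, and let $\Sigma$ be its complement.
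\begin{itemize}
\item (Cheeger, Jiang and Naber \cite{CJN}) In a bounded region, the $r$-neighbourhood of $\Sigma$ has volume $O(r^2)$. So logarithmic cutoff functions of the distance to $\Sigma$ have arbitrarily small energy.
\item (Liu and Sz\'ekelyhidi \cite[Theorem 1.4]{LS}) If $y_i\to y\in\mathcal R$, then for large $i$ a ball of fixed radius about $y_i$ carries a holomorphic chart $z_i$, which is a Gromov-Hausdorff approximation to its image, with error a small fraction of the radius. After shrinking the ball, $|dz_i|\leq C$, and the image contains a Euclidean ball of fixed radius about $z_i(y_i)$.
\end{itemize}

In this section $o(1)$ refers to $i\to\infty$, and we pass to subsequences freely. Suppose the proposition fails. Then there are real 1-forms $\beta_i$ on $B_{10}$ of mean square one, orthogonal in $L^2$ to the $du_i^a$, with $\norm{\nabla\beta_i}\to0$. By the Poincar\'e inequality and a smooth truncation, we may assume
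\begin{equation}\label{beta}
|\beta_i|\leq2,\qquad\norm{\nabla\beta_i}+\norm{\,|\beta_i|-1}+\sum_a\norm{\langle\beta_i,du_i^a\rangle}\to0.
\end{equation}

\subsection{Primitives on the regular set}

\begin{lem}\label{primitive}
Near each $y\in\mathcal R\cap B_{10}$ there are uniformly Lipschitz functions $h_i$, on balls of fixed radius, with $\norm{\beta_i-dh_i}\to0$.
\end{lem}

\begin{proof}
Work in the chart $z_i$, where $\omega_0\leq C\omega_i$. Let $\alpha_i=\beta_i^{1,0}$. Forms with constant coefficients have bounded norm in $g_i$. Wedging with them shows that $\alpha_i$ is bounded in Euclidean $L^2$, and that $d\alpha_i\to0$ in Euclidean $L^1$. By the Bochner-Martinelli formula, $\alpha_i$ converges in Euclidean $L^1_{loc}$ to a closed holomorphic form $dh$. The forms $\alpha_i-d(h\circ z_i)$ are bounded in $g_i$, and their $g_i$ norms tend to zero in $L^1(\omega_0^n)$.

To change the measure, write $\omega_0^n=J_i\omega_i^n$. We have $J_i\leq C$, the integral of $J_i$ over a smaller ball is bounded below, and $\I\partial\db\log J_i=\Ric(\omega_i)\geq-\delta_i\omega_i$. By the weak Harnack inequality, $\log J_i$ is locally bounded in $L^1(\omega_i^n)$. So $\{J_i<t\}$ has volume $O(1/|\log t|)$, uniformly in $i$. The convergence therefore holds in measure for $\omega_i^n$, hence in $L^2$. Take $h_i=2\operatorname{Re}(h\circ z_i)$.
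\end{proof}

For $N\geq1$ consider the unitary connection $d_N=d-\I N\beta_i$ on the trivial line bundle.

\begin{lem}\label{section}
For each $\epsilon>0$ there is $N\geq1$ such that for large $i$, there is a function $s_i^0$ on $B_9$ with $|s_i^0|\leq1$ and $\norm{d_Ns_i^0}+\norm{1-|s_i^0|}\leq\epsilon$.
\end{lem}

\begin{proof}
Choose a logarithmic cutoff $\chi$ vanishing near $\Sigma$, with $\norm{d\chi}+\norm{1-\chi}<\epsilon/2$ on $B_9$. Cover its support in $\overline{B_9}$ by finitely many balls, on whose doubles Lemma \ref{primitive} gives functions $h_{a,i}$ converging uniformly to $h_a$. Fix a subordinate Lipschitz partition of unity $\chi_a$. The cutoffs are made from distance functions, and we define them on the manifolds by the same formulae.

The differences $h_a-h_b$ are locally constant, so take finitely many values on the overlaps of the closed balls. By the pigeonhole principle, there is an integer $N\geq 1$ for which all these values multiplied by $N$ are as close to $2\pi\Z$ as we wish. Put
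\[
s_i^0=\chi\sum_a\chi_ae^{\I Nh_{a,i}}.
\]
On overlaps the exponentials almost agree. So $|s_i^0|$ is close to $\chi$, and the terms of $d_Ns_i^0$ containing $d\chi_a$ almost cancel, because $\sum d\chi_a=0$. The terms containing $N(dh_{a,i}-\beta_i)$ tend to zero, and what remains is bounded by $|d\chi|$.
\end{proof}

\subsection{The proof of Proposition \ref{topologicalgap}}

Fix a small $\epsilon$ and the corresponding $N$. The constants $C$ below are independent of $\epsilon,N,i$. Let $s_i$ minimise $\norm{d_Ns}$ on $B_9$ with the boundary values of $s_i^0$, and put $\alpha=d_Ns_i$. Since $|s_i|$ is subharmonic, $|s_i|\leq1$. We have $\norm\alpha\leq\epsilon$, and $\norm{s_i-s_i^0}\leq C\epsilon$ by the Kato and Poincar\'e inequalities. Moreover
\[
d_N^*\alpha=0,\qquad|d_N\alpha|\leq N|d\beta_i|.
\]

We show that $\alpha$ is small even near $\Sigma$. Put $G=(\epsilon^2+|\alpha|^2)^{1/2}$. The twisted Bochner formula for 1-forms involves only the Ricci curvature and the curvature of $d_N$. Test it against $\varphi\alpha/G$, with $\varphi\geq0$ compactly supported. With $\nabla$ the twisted connection, this gives
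\[
\int\langle\nabla G,\nabla\varphi\rangle+\int\varphi\,\frac{|\nabla\alpha|^2-|\nabla G|^2}{G}
\leq\int\langle W,\nabla\varphi\rangle+C\int\varphi\Big(N|d\beta_i|\,\Big|\nabla\frac\alpha G\Big|+(\delta_i+N|d\beta_i|)|\alpha|\Big),
\]
where the vector field $W$ is independent of $\varphi$ and $|W|\leq CN|d\beta_i|$. Differentiating the unit vector $(\epsilon,\alpha)/G$ shows $|\nabla(\alpha/G)|^2\leq(|\nabla\alpha|^2-|\nabla G|^2)/G^2$. So the term with $\nabla(\alpha/G)$ can be absorbed, at the cost of $C\epsilon^{-1}N^2|d\beta_i|^2$. We obtain
\[
\int\langle\nabla G,\nabla\varphi\rangle\leq\int\big(\varphi E+\langle W,\nabla\varphi\rangle\big),\qquad\norm E_{L^1}+\norm W\to0.
\]
Let $v_i$ solve the corresponding equality on $B_8$ with zero boundary values. Then $\norm{v_i}_{L^1}\to0$ by duality, since Dirichlet solutions with bounded source are bounded in $L^\infty\cap W^{1,2}$. The mean value inequality for the subharmonic function $G-v_i$ gives
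\[
|\alpha|\leq C\epsilon+|v_i|+o(1)\quad\text{on }B_5.
\]

Now $s_i$ converges in $L^1$ to a function $s$ on the limit. We have $|ds_i|\leq|\alpha|+2N$ and $|d|s_i||\leq|\alpha|$. By the $L^1$ Poincar\'e inequality on all small balls, $s$ is $CN$-Lipschitz and $|s|$ is $C\epsilon$-Lipschitz on $T=\{x\in\R^k:|x|\leq1\}\times F$. So $|s|=1+O(\epsilon)$ everywhere on $T$. By the topological hypothesis, $s=|s|e^{\I\theta}$ for a real $CN$-Lipschitz function $\theta$ on $T$.

Approximate $\theta$ uniformly by $CN$-Lipschitz functions $\theta_i$ on the manifolds, and put $t_i=e^{-\I\theta_i}s_i$. Then $\norm{t_i-1}_{L^1}\leq C\epsilon$ on $\{|u_i|<1\}$ for large $i$, and
\begin{equation}\label{dt}
dt_i=e^{-\I\theta_i}\alpha+\I(N\beta_i-d\theta_i)t_i.
\end{equation}
Let $\zeta\geq 0$ be a fixed bump function of $u_i$ supported in $\{|u_i|<1\}$. By (\ref{beta}), $\operatorname{div}(\zeta\beta_i)\to0$ in $L^1$. So $\int\zeta\langle dt_i,\beta_i\rangle$ and $\int\zeta\langle d\theta_i,\beta_i\rangle$ both tend to zero. Pairing (\ref{dt}) with $\zeta\beta_i$ gives
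\[
N\int\zeta\leq C\epsilon N+o(1).
\]
Since $\int\zeta\geq c$, this is false for small $\epsilon$. \qed

\section{The structure of the collapse}\label{structuresection}

Suppose Theorem \ref{structure} fails for some $\epsilon$. Then there is a sequence $X_i$ with $\Vol X_i\to0$, in which the closed set $E_i$ of points that are neither $\epsilon$-flat nor $\epsilon$-fibred has relative volume at least $\epsilon$. We continue to pass to subsequences without comment.

\subsection{The blow up at a typical point}

We use the rescaling theorem of Kapovitch and Wilking \cite[Theorem 5.1]{KW}. Suppose pointed manifolds of dimension greater than $k$, with Ricci lower bounds tending to zero, converge to $\R^k$. Then along a subsequence there are a compact space $F$ which is not a point, factors $\lambda_i\to\infty$, and subsets $G_i$ of the unit balls with relative volume tending to one, such that after multiplying distances by $\lambda_i$, every limit based at points of $G_i$ is $\R^k\times F$.

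\begin{lem}\label{blowup}
After rescaling by factors tending to infinity, and for suitable base points, $X_i$ converges without collapsing to $\R^k\times F$, where $k\geq1$ and $F$ is compact and not a point. Moreover $E_i$ occupies a definite fraction of the unit ball.
\end{lem}

\begin{proof}
Suppose we have a collapsing convergent sequence whose limit is not a point, and in which $E_i$ occupies a definite fraction of a fixed ball. The original sequence is of this kind. The restriction of the normalised measure to $E_i$ has a nonzero limit with bounded density. Almost every point of the limit has a Euclidean tangent cone \cite{CC}, so we can choose such a point which is a Lebesgue point of positive density. Rescaling slowly there, we get convergence to $\R^k$, with $E_i$ occupying a definite fraction of the unit ball. Here $k\geq1$, and $k<2n$ by volume convergence.

Apply the rescaling theorem. The balls of radius $\lambda_i^{-1}$ about a maximal $\lambda_i^{-1}$-separated subset of $E_i\cap G_i$ cover this set with bounded overlap. So $E_i$ occupies a definite fraction of one of them, and we take its centre as the new base point. The new limit is $\R^k\times F$. If the convergence is still collapsing, we repeat the procedure. The Euclidean tangent cones of $\R^k\times F$ have dimension greater than $k$, so the procedure stops.
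\end{proof}

From now on $X_i$ carries the rescaled metric $\omega_i$. Fix a point $y\in\mathcal R\subset\R^k\times F$ in the support of the limiting density of $E_i$, and points $y_i\to y$. It suffices to show that for large $i$, almost all points in a ball of fixed radius about $y_i$ are $\epsilon$-flat or $\epsilon$-fibred for the original metric.

\subsection{Unwinding the flat directions}

The space $F$ is semi-locally simply connected \cite{Wa}. Any normal cover of $\R^k\times F$, with group $\Gamma$, is the equivariant limit of $\Gamma$-covers $\hat X_i$ of balls $B(y_i,R_i)$, with $R_i\to\infty$ slowly. This is the construction of Sormani and Wei \cite{SW}: balls of some fixed radius in the limit are evenly covered, so the transition cocycle can be pulled back by the Gromov-Hausdorff approximations. In particular the splitting theorem \cite{CC} applies to these covers. By the argument of Cheeger and Gromoll for cocompact actions, a normal cover of $F$ is the product of a Euclidean space and a compact space.

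Put $\Gamma_0=\pi_1(F)$, and let $\Gamma_{j+1}$ be the intersection of the kernels of all homomorphisms $\Gamma_j\to\Z$. These subgroups are characteristic. The cover of $F$ defined by $\Gamma_j$ is $\R^{l_j}\times F_j$ with $F_j$ compact, so $\Gamma_j=\pi_1(F_j)$ is finitely generated. If $\Gamma_{j+1}\neq\Gamma_j$, the quotient is infinite and free abelian, and $l_{j+1}>l_j$. So the series stabilises. We obtain a normal cover
\[
\R^l\times F_*\to\R^k\times F,\qquad l\geq k\geq1,
\]
where $F_*$ is compact and $\operatorname{Hom}(\pi_1(F_*),\Z)=0$. The deck group $\Gamma$ is an iterated extension of finitely generated free abelian groups. This has two consequences.
\begin{itemize}
\item Every nontrivial subgroup of $\Gamma$ surjects onto $\Z$. So a compact connected submanifold of $B(y_i,R_i)$ with $b_1=0$ lifts isomorphically to $\hat X_i$.
\item The group $\Gamma$ is torsion free. It preserves the product structure and acts properly on $\R^l$, hence freely. By cocompactness modulo $\R^k$, nontrivial elements move all points of $\R^l$ by a definite amount.
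\end{itemize}

If $F_*$ is a point, then $F$ is a closed flat manifold of dimension $2n-k$. All points in a fixed ball about $y_i$ are then $\epsilon$-flat for large $i$, and we are done.

So assume $F_*$ is not a point, and rescale by a constant to make $\diam F_*\leq1$. Proposition \ref{topologicalgap} applies to $\hat X_i$ with any sequence of base points at distance at most $R_i/2$ from a lift $\hat y_i$ of $y_i$, provided $R_i$ grows slowly. It therefore gives a single $\kappa$ for all these base points. By Theorem \ref{local}, $l=2m$, and for large $i$ there is a tube around each slice $\{w\}\times F_*$ in any given bounded region, with $\rho$ independent of the region. The maps converge to the projections, so each fibre is $o(1)$-close to a slice.

Decreasing $\rho$, the second consequence above shows that the tubes embed in $X_i$. The images of the slices in $\R^k\times F$ are equal or disjoint. So Lemma \ref{gluing} applies to any fixed finite collection of tubes, both in $X_i$ and in $\hat X_i$. The regular fibres have dimension $d=n-m$, and $0<d<n$.

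\subsection{From local to global fibrations}

Let $(U,f)$ be the tube at $y_i$, and let $Z$ be a regular fibre. All regular fibres have the same volume. Integrating $f^*\omega_0^m\wedge\omega_i^d$ over $U'$ shows $\Vol Z\leq V$, with $V$ independent of $i$.

A $d$-cycle close to a regular fibre lies in $U$, so is a sum of regular fibres, and by its volume it is a single one. Thus the connected set of regular values parametrises an open subset of the cycle space of $X_i$. Let $Y$ be the normalisation of the irreducible component containing it. It has dimension $m$, and it is compact because $X_i$ is K\"ahler \cite{Fu}. Let $\mathcal Z\to Y$ be the universal family. The evaluation map $\mathcal Z\to X_i$ is surjective and generically finite.

\begin{rmk}
For a general local fibration the evaluation map need not have degree one. Lines on a cubic 3-fold are an example, and the same phenomenon occurs on manifolds with trivial canonical bundle (\cf \cite[section 3]{Ba}). We must use the metric to exclude a member of the family which returns and crosses the tube.
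\end{rmk}

Fix a small ball $B$ about $y_i$, well inside both $U''$ and the chart $z_i$. Since $|dz_i|\leq C$, Lelong's inequality in the chart shows that every compact complex submanifold meeting $B$ has volume at least $c$. A point has volume one by convention.

\begin{lem}\label{crossing}
There are constants $c,R_0>0$ such that the following holds for large $i$. Let $Z'$ be a compact connected complex submanifold of dimension $d$ and volume at most $V$. Suppose it passes through a point $x\in B$ lying on a regular fibre, and is not that fibre. Then
\[
Z'\subset B(y_i,R_0),\qquad\int_{Z'\cap U'}|d(f|_{Z'})|^2\geq c.
\]
The same holds in $\hat X_i$.
\end{lem}

\begin{proof}
Fix a large $L$. Cover $B(y_i,L)$ by finitely many sets $U''_\alpha$, including $U''$, and glue the tubes to a proper map $\pi$ on $\bigcup U'_\alpha$. Let $Z^\circ$ be the component of $Z'\cap\bigcup U'_\alpha$ through $x$. If $\pi$ were constant on $Z^\circ$, then $Z^\circ$ would be compact, and $Z'=Z^\circ$ would be the fibre through $x$. So the proper map $\pi|_{Z^\circ}$ has generic rank $j\geq1$.

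Off a proper analytic subset of $Z^\circ$, this map is a smooth fibre bundle over its image. Since $\omega_i$ is closed, the volume of the connected component of the fibre through a point is a locally constant function. The complement of the analytic subset is connected, so this volume is constant. Some of these components meet $B$, so the constant is at least $c$.

Suppose $Z^\circ$ meets $U''_\alpha$. Then $f_\alpha(Z^\circ\cap U'_\alpha)$ is an analytic set of pure dimension $j$ in $\{|w|<\rho/2\}$ which meets $\{|w|<\rho/4\}$. Its volume is at least $c\rho^{2j}$ by Lelong's inequality. Integrating along the fibres,
\[
c\leq\int_{Z^\circ\cap U'_\alpha}f_\alpha^*\omega_0^j\wedge\omega_i^{d-j}\leq C\int_{Z'\cap U'_\alpha}|d(f_\alpha|_{Z'})|^2\leq C\Vol(Z'\cap U'_\alpha),
\]
with constants independent of $L,\alpha,i$. This proves the energy bound.

If $Z'$ leaves $B(y_i,L)$, then $Z^\circ$ contains points at all distances from $y_i$ between $1$ and $L$. The tubes have bounded diameter, so the last inequality holds in at least $cL$ disjoint tubes. Hence $L\leq CV$, and any larger $L$ serves as $R_0$. The proof in $\hat X_i$ is identical.
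\end{proof}

\begin{prop}\label{degreeone}
For large $i$, the evaluation map $\mathcal Z\to X_i$ is bimeromorphic.
\end{prop}

\begin{proof}
Over a dense Zariski open subset of $Y$, the members of the family are distinct submanifolds, diffeomorphic and homologous to $Z$. The other members sweep out a set of dimension less than $n$. So if the degree exceeds one, a general point $x\in B$ lies on a submanifold $Z'$ as in Lemma \ref{crossing}, with $b_1(Z')=0$.

By that lemma $Z'\subset B(y_i,R_0)$. It therefore lifts to a compact submanifold $\hat Z'\subset\hat X_i$ of the same volume, through the lift of $x$ near $\hat y_i$. Applying the lemma in the cover gives $\hat Z'\subset B(\hat y_i,R_0)$. On this ball the map $b$ of section \ref{Koszulsection} is defined. By Stokes' theorem, $\sum_j db_j\wedge d\bar b_j\wedge\omega_i^{d-1}$ integrates to zero on $\hat Z'$. By (\ref{eta}) this means
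\[
\int_{\hat Z'}|\partial(b|_{\hat Z'})|^2=\int_{\hat Z'}|\db(b|_{\hat Z'})|^2\leq C\eta^2V\to0.
\]
Together with (\ref{closeness}), this contradicts the energy bound in Lemma \ref{crossing}.
\end{proof}

\subsection{The proofs of Theorem \ref{structure} and Corollary \ref{corollary}}

Proposition \ref{degreeone} gives a meromorphic map $X_i\dashrightarrow Y$. Over the union of the regular fibres of $f$, the evaluation map has a holomorphic section, so is an isomorphism. These fibres are thus regular fibres of $X_i\dashrightarrow Y$. In particular the exceptional locus of the evaluation map does not dominate $Y$, so we have an almost holomorphic fibration.

The regular fibres of $f$ have $b_1=0$, and their diameters in the original metric tend to zero. So almost every point of $U$ is $\epsilon$-fibred for large $i$. This contradicts the choice of $y$, and proves Theorem \ref{structure}. \qed

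\medskip

For the corollary we show that there are no $\epsilon$-fibred points. Suppose $X\dashrightarrow Y$ is an almost holomorphic fibration whose regular fibres have $b_1=0$.

The base is dominated by a compact K\"ahler manifold, so it is bimeromorphic to one. Pulling back a K\"ahler form gives a nonzero closed positive $(1,1)$-current on $X$, which is smooth near a general fibre and restricts to zero there. Its class is not a multiple of the K\"ahler class, so $h^{1,1}(X)\geq2$.

If $X$ is a 3-fold with trivial canonical bundle, a regular fibre has trivial canonical bundle by adjunction. Since $b_1=0$, it is a K3 surface, and $Y$ is a smooth curve. A point of indeterminacy would lie in the closure of every fibre, so the fibration is holomorphic. \qed

\begin{rmk}
When $\dim Y>1$, we do not know whether the fibration in Theorem \ref{structure} can always be chosen holomorphic everywhere. The constant $v(n,\epsilon)$ comes from a compactness argument and is not effective.
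\end{rmk}

\end{document}
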